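\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\eps{\varepsilon}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cZ{{\mathcal Z}}
\def\cE{{\mathcal E}}
\def\der{{\mathsf D}}

\begin{document}

\title[Multilinear oscillatory integrals and finite witnesses]
{On multilinear oscillatory integrals\\ and finite witnesses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The question of Christ, Li, Tao and Thiele, whether every nondegenerate
polynomial phase gives power decay in multilinear oscillatory integrals, is
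answered in the negative. Power decay is shown to require a finite witness, and
this condition is shown to be sufficient for any number of pairwise transverse
subspaces. For power bounds on sublevel sets it is necessary and sufficient with
no restriction on the subspaces. For subspaces defined over the algebraic
numbers it is equivalent to nondegeneracy.
\end{abstract}
\maketitle

\section{Introduction}

Let $V_1,\dots,V_n$, $n\ge1$, be linear subspaces of $\R^m$ of any dimensions,
let $\pi_j$ be the orthogonal projection onto $V_j$, and let $K_j=V_j^\perp$ be
its nullspace. We study the forms
\begin{equation}\label{form}
\Lambda_\lambda(f_1,\dots,f_n)=\int_{\R^m}e^{i\lambda P(x)}
\prod_{j=1}^n f_j(\pi_j x)\,\eta(x)\,dx,
\end{equation}
where $P$ is a real polynomial, $\lambda\in\R$, $\eta\in C^1_0(\R^m)$, and the
$f_j$ are bounded Borel functions. Only the nullspaces matter, so in examples
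$\pi_j$ will be replaced by any convenient linear map with nullspace $K_j$.

\begin{definition}
$P$ has the \emph{power decay property} in an open set $U$ if for each
$\eta\in C^1_0(U)$ there are $\delta>0$ and $C<\infty$ with
\begin{equation}\label{decay}
|\Lambda_\lambda(f_1,\dots,f_n)|\le C(1+|\lambda|)^{-\delta}\prod_j\|f_j\|_\infty
\quad\text{for all $\lambda$ and all $f_j$.}
\end{equation}
\end{definition}

\begin{definition}
$P$ is \emph{degenerate} if $P=\sum_jp_j\circ\pi_j$ for some polynomials $p_j$,
and \emph{nondegenerate} otherwise.
\end{definition}

A degenerate phase can be absorbed into the $f_j$, and gives no decay. Christ,
Li, Tao and Thiele \cite{cltt} asked whether this is the only obstruction.

\begin{question}
Does every nondegenerate polynomial have the power decay property?
\end{question}

They proved that it does for hyperplanes, for $n<2m$ lines in general position,
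and for other subspaces in general position when $n$ is suitably small. They
also treated simply nondegenerate phases, which are those detected by a product
of directional derivatives, one from each $K_j$. Christ \cite{reduction}
obtained decay for generic subspaces with
$2\max_j\dim V_j+\sum_j\dim V_j\le2m$, and Christ and Oliveira e Silva
\cite{cos} treated a class of trilinear forms. Dong, Maldague and Villano
\cite{dmv} handled special phases for six lines on a light cone in $\R^3$. None
of these results applies to a quadratic phase and many lines on a light cone.

We show that the answer is no, and that the additional obstruction is
arithmetic. For example, if $\theta\ne0,\pm1$, then
\begin{equation}\label{four}
\int_{\R^4}e^{i\lambda x_2y_1}\prod_{t\in\{0,1,-1,\theta\}}
f_t(x_1+tx_2,\,y_1+ty_2)\,\eta(x,y)\,dx\,dy
\end{equation}
has a nondegenerate phase, but has power decay if and only if $\theta$ is
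algebraic. The reason is that for transcendental $\theta$ the phase is a sum of
\emph{nonmeasurable} functions of the four projections. Such a decomposition can
be imitated by step functions on a set of measure $|\lambda|^{-o(1)}$.

Our positive results say that there is no further obstruction when the
subspaces are pairwise transverse, and in particular for any number of lines.
For the associated sublevel set problem we prove this for arbitrary subspaces.
For oscillatory integrals with subspaces that intersect nontrivially we prove
the necessity of our condition, but its sufficiency remains open; see
\S\ref{sec:further}.

\section{Results}

\subsection{Further definitions}

A finitely supported function $\mu:\R^m\to\Z$ will be called \emph{balanced} if
\[
\sum_{y:\,\pi_jy=u}\mu(y)=0\qquad\text{for every $j$ and every $u\in V_j$.}
\]
Write $\mu(P)=\sum_y\mu(y)P(y)$. The next notion is due to Christ
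\cite{sublevel}.

\begin{definition}
A \emph{finite witness} for $P$ is a balanced $\mu$ with $\mu(P)\ne0$.
\end{definition}

Let $\cP_d$ be the space of real polynomials of degree $\le d$, where $d\ge1$.
Those with no finite witness form a subspace $\cZ_d$, which contains the
degenerate ones. Let $\|P\|_*$ be the norm of the class of $P$ in
$\cP_d/\cZ_d$, for some fixed norm on that space. Thus $\|P\|_*>0$ exactly when
$P$ has a finite witness. As in \cite{cltt}, $\{V_j\}$ has the \emph{uniform
power decay property} if for each $d$, \eqref{decay} holds with uniform
constants for all $P\in\cP_d$ whose distance from the degenerate polynomials is
at least $1$.

The collection $\{V_j\}$ is \emph{transverse} if $V_i\cap V_j=\{0\}$ whenever
$i\ne j$. Any collection of distinct lines is transverse. So is any collection
of subspaces of dimension $\kappa\le m/2$ in general position, meaning that any
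$k$ of them span a space of dimension $\min(k\kappa,m)$. The collection is
\emph{algebraic} if, after an invertible linear change of variables, each $K_j$
is spanned by vectors with algebraic coordinates.

\subsection{Decay for oscillatory integrals}

\begin{theorem}\label{thm:decay}
Let $\{V_j\}$ be transverse and $d\ge1$. There is $\delta>0$, and for each ball
$B$ there is $C<\infty$, such that
\[
|\Lambda_\lambda(f_1,\dots,f_n)|\le C\|\eta\|_{C^1}
\big(1+|\lambda|\,\|P\|_*\big)^{-\delta}\prod_j\|f_j\|_\infty
\]
for all $P\in\cP_d$, $\eta\in C^1_0(B)$, $\lambda\in\R$ and $f_j$.
\end{theorem}

\begin{theorem}\label{thm:necessary}
Let $\{V_j\}$ be arbitrary. A polynomial with no finite witness does not have
the power decay property in any nonempty open set.
\end{theorem}

Thus \emph{for transverse subspaces, power decay holds if and only if $P$ has a
finite witness}. There is no restriction on $n$, on the degree, or on the
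arithmetic nature of the data. It remains to compare this condition with
nondegeneracy.

\begin{theorem}\label{thm:algebraic}
If $\{V_j\}$ is algebraic, then every nondegenerate polynomial has a finite
witness.
\end{theorem}

The rational case is due to Christ \cite{sublevel}, who left open whether any
hypothesis is needed. Theorems \ref{thm:decay} and \ref{thm:algebraic} give the
following, which is new even for rational lines.

\begin{corollary}\label{cor:algebraic}
Every transverse algebraic collection has the uniform power decay property.
\end{corollary}

For lines in general position with arbitrary real coefficients we can locate
the exact threshold.

\begin{theorem}\label{thm:lines}
Let $m\ge3$. If $n\le2m$, then any $n$ lines in general position in $\R^m$ have
the uniform power decay property. If $n>2m$, there are $n$ lines in general
position and a nondegenerate quadratic polynomial with no finite witness, and
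hence without power decay.
\end{theorem}

The range $n<2m$ is \cite[Theorem 2.1]{cltt}. The next result shows that no
slower rate of decay can hold for all nondegenerate phases either.

\begin{theorem}\label{thm:four}
The phase in \eqref{four} is nondegenerate for every $\theta\ne0,\pm1$. It has
the power decay property if and only if $\theta$ is algebraic. Let
$\Theta:[0,\infty)\to(0,1]$ decrease to $0$, and let $\eta\ge0$ equal $1$ on
$[0,1]^4$. Then there is a $\theta$ for which no bound
$|\Lambda_\lambda|\le C\,\Theta(|\lambda|)\prod_t\|f_t\|_\infty$ holds.
\end{theorem}

Theorem \ref{thm:decay} has a relative over finite fields in the true complexity
problem of Gowers and Wolf \cite{gw}. Manners \cite{manners} solved that problem
with polynomial bounds by iterated use of the Cauchy--Schwarz inequality, and
showed that the bounds cannot be uniform in the coefficients of the linear
forms. We do not use his results.

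\subsection{Measures of sublevel sets}

For a ball or cube $B$ and Borel functions $g_j:V_j\to\R$ set
\[
E_\eps=\Big\{x\in B:\ \Big|P(x)-\sum_jg_j(\pi_jx)\Big|<\eps\Big\},
\qquad S_B(\eps)=\sup_{g_1,\dots,g_n}|E_\eps|.
\]
Here the characterization is complete.

\begin{theorem}\label{thm:sublevel}
Let $\{V_j\}$ be arbitrary and $d\ge1$.
\begin{enumerate}
\item[(a)] There is $\delta>0$, and for each $B$ there is $C<\infty$, such that
$S_B(\eps)\le C(\eps/\|P\|_*)^\delta$ for all $P\in\cP_d\setminus\cZ_d$ and all
$\eps>0$.
\item[(b)] If $P\in\cZ_d$, then for each $B$ and $\gamma>0$ one has
$S_B(\eps)\ge\eps^\gamma$ for all sufficiently small $\eps$.
\end{enumerate}
\end{theorem}

Christ \cite{sublevel} proved that $S_B(\eps)\to0$ when $P$ has a finite
witness, using the multidimensional Szemer\'edi theorem, and asked for a power
bound. Part (a) supplies it. The 2003 preprint version of \cite{cltt} asserts, as
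Theorem 2.8, a power bound for every nondegenerate $P$. By (b) and Theorem
\ref{thm:lines} that assertion is false; the difference operators in its proof
need not annihilate the functions $g_j\circ\pi_j$.

\smallskip
The algebra of witnesses, including the existence and nonexistence statements
needed for Theorems \ref{thm:algebraic}, \ref{thm:lines} and \ref{thm:four}, is
in \S\ref{sec:algebra}. In \S\ref{sec:words} we prove decay under a
noncommutative strengthening of the witness condition. In
\S\ref{sec:transverse} we show that for transverse subspaces this strengthening
is automatic. Upper bounds for sublevel sets are proved in
\S\ref{sec:sublevel}, and lower bounds in \S\ref{sec:lower}.

We use two standard estimates \cite[Propositions 2.1 and 2.2]{sw}. If $Q$ is a
real polynomial of degree $\le d$ on $\R^N$, $\|Q\|$ is the sum of the absolute
values of its coefficients, $B$ is a ball, and $\zeta\in C^1_0(B)$, then
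\begin{gather}
\Big|\int e^{iQ}\zeta\Big|\le C\|\zeta\|_{C^1}\big(1+\|Q-Q(0)\|\big)^{-1/d},
\label{vdc}\\
|\{x\in B:|Q(x)|\le\eps\}|\le C(\eps/\|Q\|)^{1/d},\label{remez}
\end{gather}
where $C$ depends only on $N,d,B$. We also use the fact that there are finitely
many balanced $\mu_1,\dots,\mu_r$ with
\begin{equation}\label{norm}
\|P\|_*\le C\max_i|\mu_i(P)|\qquad(P\in\cP_d).
\end{equation}
This holds because $\cP_d$ has finite dimension and $\cZ_d$ is the common
nullspace of the balanced $\mu$.

\section{Algebraic aspects of finite witnesses}\label{sec:algebra}

\begin{lemma}\label{lem:abstract}
$P$ has no finite witness if and only if $P=\sum_jg_j\circ\pi_j$ for some
functions $g_j:V_j\to\R$, not necessarily measurable.
\end{lemma}

\begin{proof}
A balanced $\mu$ annihilates every such sum. Conversely, write $\Q[X]$ for the
rational vector space with basis $X$. If $P$ has no finite witness, then the
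$\Q$-linear map $\mu\mapsto\mu(P)$ vanishes on the nullspace of the map
$\Q[\R^m]\to\bigoplus_j\Q[V_j]$ induced by the $\pi_j$. It therefore factors
through a $\Q$-linear map $\bigoplus_j\Q[V_j]\to\R$. The values of the latter on
basis elements are the required $g_j$.
\end{proof}

\subsection{Algebraic subspaces}

\begin{proof}[Proof of Theorem \ref{thm:algebraic}]
Let $P\in\cP_d$ be nondegenerate. Some linear functional on $\cP_d$ annihilates
the degenerate polynomials but not $P$. Write it as $Q\mapsto LQ(0)$, where $L$
is a constant coefficient differential operator of order $\le d$, regarded as an
element of the symmetric algebra of $\R^m$. Using coordinates adapted to
$V_j\oplus K_j$, one sees that $L$ lies in the ideal generated by $K_j$, for
each $j$.

We may assume that each $K_j$ is spanned by $K_j\cap k^m$, for a number field
$k\subset\R$. Let $\Gamma\subset\R^m$ be the additive group generated by a
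$\Q$-basis of $k^m$. Put $U=\Gamma\otimes_\Z\R=(k\otimes_\Q\R)^m$, and let
$\mathrm{ev}:U\to\R^m$ be the linear extension of the inclusion of $\Gamma$. The
subspace $U_j=(K_j\cap k^m)\otimes_\Q\R$ is spanned by $\Gamma\cap K_j$ and is a
$k\otimes\R$-submodule of $U$.

The ring $k\otimes\R$ is a finite product of fields, and the multiplication map
$k\otimes\R\to\R$ is the projection onto one factor. Let $e$ be the unit of that
factor, so that $e(a\otimes1)=e(1\otimes a)$ for $a\in k$. Define
$\iota:\R^m\to U$ by $\iota(x)=e(1\otimes x)$. Then $\mathrm{ev}\circ\iota$ is
the identity, and $\iota(v)=e(v\otimes1)\in U_j$ for $v\in K_j\cap k^m$. Hence
$\iota(K_j)\subset U_j$.

Let $R=\R[\Gamma]$ be the group ring, with basis $[\gamma]$. It is Noetherian.
Its completion $\widehat R$ at the augmentation ideal is identified, by
$[\gamma]\mapsto\exp\gamma$, with the completed symmetric algebra of $U$. Let
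$I_j\subset R$ be the ideal generated by the elements $[\gamma]-1$ with
$\gamma\in\Gamma\cap K_j$. Since $\exp\gamma-1$ is $\gamma$ times a unit,
$I_j\widehat R$ is the ideal generated by $U_j$, and so contains $\iota(L)$. The
completion is flat over $R$, and flat extension commutes with finite
intersections of ideals \cite[Theorems 7.4 and 8.8]{matsumura}. Therefore
$\iota(L)\in(\bigcap_jI_j)\widehat R$. Since $R$ is dense in $\widehat R$, some
$\mu\in\bigcap_jI_j$ agrees with $\iota(L)$ modulo terms of degree $>d$.

Let $u\in U$ act on $\cP_d$ as $\mathrm{ev}(u)\cdot\nabla$. Then $\iota(L)$ acts
as $L$, terms of degree $>d$ act as zero, and by Taylor's formula $[\gamma]$
acts as translation by $\gamma$. Thus $\mu(P)=LP(0)\ne0$. Since $\mu\in I_j$,
its sums over the fibers of $\pi_j$ vanish. On the finite support of $\mu$ these
are linear conditions with integer coefficients. So $\mu$ is a real linear
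combination of balanced integer-valued functions, one of which is a witness.
\end{proof}

\subsection{Phases without a witness}\label{sub:examples}

A derivation of $\R$ is an additive map $\der:\R\to\R$ with
$\der(ab)=a\der b+b\der a$. If $\theta$ is transcendental there is a derivation
with any prescribed value at $\theta$: extend $\theta$ to a transcendence basis,
and recall that in characteristic zero derivations extend to algebraic
extensions. The use of derivations to solve linear functional equations is
classical.

For distinct reals $t_1,\dots,t_r$ put $c_j=\prod_{i\ne j}(t_j-t_i)^{-1}$. By
Lagrange interpolation,
\begin{equation}\label{lagrange}
\sum_jc_jt_j^k=0\qquad(0\le k\le r-2).
\end{equation}

\emph{Four planes.} Take $(t_1,\dots,t_4)=(0,1,-1,\theta)$, and write
$u_j=x_1+t_jx_2$ and $v_j=y_1+t_jy_2$. The operator
$\partial_{x_1}\partial_{y_2}-\partial_{x_2}\partial_{y_1}$ annihilates every
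polynomial in $(u_j,v_j)$ but not $P=x_2y_1$, so $P$ is nondegenerate. On the
other hand $x_2y_2=\frac12(u_2v_2+u_3v_3)-u_1v_1$, so there are polynomials with
$\sum_jp_j(u_j,v_j)=\theta x_2y_2$. Given $\phi:\R\to\R$, put
\[
g_j(u,v)=c_4^{-1}c_j\,\phi(u)v-p_j(u,v).
\]
Suppose that at some point $x$ there are numbers $a,b,z$ with
\begin{equation}\label{phi}
\phi(u_j)=a+bt_j\quad(j\le3),\qquad\phi(u_4)=a+bt_4+z.
\end{equation}
Then \eqref{lagrange} gives, for every $y$,
\begin{equation}\label{error}
P-\sum_jg_j(u_j,v_j)=(x_2-z)(y_1+\theta y_2).
\end{equation}
If $\theta$ is transcendental, let $\phi=\der$ with $\der\theta=1$. Then
\eqref{phi} holds at every $x$, with $a=\der x_1$, $b=\der x_2$ and $z=x_2$. By
Lemma \ref{lem:abstract}, $P$ has no finite witness.

\emph{Lines.} Let $m\ge3$ and $n>2m$, let $\theta>0$ be transcendental, and put
\[
t_j=\sqrt{\theta+j},\qquad\ell_j(x)=\sum_{k=0}^{m-1}t_j^kx_k\qquad(1\le j\le n).
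\]
These forms are in general position by Vandermonde's determinant. The operator
$\partial_0\partial_2-\partial_1^2$ annihilates every polynomial in $\ell_j$, so
$P=x_1^2$ is nondegenerate. Choose $\der$ with $\der\theta=2$, so that
$\der t_j=1/t_j$. Then
\[
\der(\ell_j(x))=q_x(t_j)+x_1/t_j,
\]
where $q_x$ is a polynomial of degree $\le m-1$ that does not depend on $j$.
Apply \eqref{lagrange} to $t_1,\dots,t_{2m+1}$. It gives
\[
\sum_{j=1}^{2m+1}c_jt_j\big(\der(\ell_j(x))\big)^2=x_1^2\sum_{j=1}^{2m+1}c_j/t_j.
\]
The last sum is nonzero, since otherwise \eqref{lagrange} and Vandermonde's
determinant would force every $c_j$ to vanish. Hence $P$ has no finite witness.
This proves the second half of Theorem \ref{thm:lines}, given Theorem
\ref{thm:necessary}.

\subsection{The case of $2m$ lines}

The next lemma and Theorem \ref{thm:decay} give the case $n=2m$ of Theorem
\ref{thm:lines}.

\begin{lemma}
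Let $m\ge2$, and let $\ell_1,\dots,\ell_{2m}$ be linear forms on $\R^m$, any $m$
of which are independent. A polynomial with no finite witness is degenerate.
\end{lemma}

\begin{proof}
Write $P=\sum_jg_j\circ\ell_j$ as in Lemma \ref{lem:abstract}, and let
$\Delta_hf(x)=f(x+h)-f(x)$. Fix $j$ and split the other $2m-1$ forms into three
groups of size at most $m-1$. Choose $h_i$ annihilated by the $i$th group, with
$\ell_j(h_i)=1$. Applying $\Delta_{s_1h_1}\Delta_{s_2h_2}\Delta_{s_3h_3}$ shows
that $\Delta_{s_1}\Delta_{s_2}\Delta_{s_3}g_j(u)$ is a polynomial in $(s,u)$. So
all differences of $g_j$ of some fixed order vanish, and $g_j$ agrees on $\Q$
with a polynomial $p_j$. The third differences of $g_j$ and $p_j$ are
polynomials that agree on $\Q^4$, and hence everywhere. After subtracting the
$p_j$ we may assume that all third differences of all $g_j$ vanish.

Then $\deg P\le2$, and $b_j(s,t)=\Delta_s\Delta_tg_j(0)$ is symmetric and
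additive in each variable. Moreover $\sum_jb_j(\ell_jx,\ell_jy)=H(x,y)$, where
$H$ is the Hessian form of $P$. It suffices to solve this equation with each
$b_j$ a real multiple $\beta_jst$. Indeed $P-\frac12\sum\beta_j\ell_j^2$ is then
affine, and affine functions are degenerate because the $\ell_j$ span.

Let $(v_i)_{i\le m}$ and $(w_k)_{k>m}$ be the bases dual to $(\ell_i)_{i\le m}$
and $(\ell_k)_{k>m}$. Taking $x=sv_i$ and $y=tw_k$ gives
\begin{equation}\label{gain}
b_i\big(s,\ell_i(w_k)t\big)+b_k\big(\ell_k(v_i)s,t\big)=H(v_i,w_k)\,st
\qquad(i\le m<k).
\end{equation}
By bilinearity it suffices to solve \eqref{gain} by real multiples of $st$. The
coefficients $\ell_i(w_k)$ and $\ell_k(v_i)$ are nonzero. So the equations with
$i=1$ or $k=2m$ express each $b_j$ as $\pm b_1$, with rescaled arguments, plus a
real multiple of $st$. After substitution and rescaling, the remaining equations
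take the form
\[
T_rb_1=a_r\,st,\qquad\text{where }T_rb(s,t)=b(\alpha_rs,t)-b(s,\alpha_r't),
\]
with real constants $a_r,\alpha_r,\alpha_r'$. We need a $\beta$ with
$\beta(\alpha_r-\alpha_r')=a_r$ for all $r$.

The operators $T_r$ commute, and $T_r$ multiplies $st$ by $\alpha_r-\alpha_r'$.
Hence $a_r(\alpha_q-\alpha_q')=a_q(\alpha_r-\alpha_r')$ for all $q,r$. If some
$\alpha_q\ne\alpha_q'$, take $\beta=a_q/(\alpha_q-\alpha_q')$. Otherwise
$a_r=b_1(\alpha_r,1)-b_1(1,\alpha_r)=0$ by symmetry, and we take $\beta=0$.
\end{proof}

\section{The case of a balanced word}\label{sec:words}

In this section the subspaces are arbitrary. Let
$w=y_1^{\nu_1}\cdots y_N^{\nu_N}$, with $y_a\in\R^m$ and $\nu_a=\pm1$, be a word
in the free group on the set $\R^m$. Call $w$ \emph{balanced} if for each $j$
the word $(\pi_jy_1)^{\nu_1}\cdots(\pi_jy_N)^{\nu_N}$ is trivial in the free
group on the set $V_j$. Put $w(P)=\sum_a\nu_aP(y_a)$.

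\begin{proposition}\label{prop:word}
Let $w$ be a balanced word and $d\ge1$. There is $\delta>0$, and for each ball
$B$ there is $C<\infty$, such that for $P\in\cP_d$ and $\eta\in C^1_0(B)$,
\[
|\Lambda_\lambda(f_1,\dots,f_n)|\le C\|\eta\|_{C^1}
\big(1+|\lambda w(P)|\big)^{-\delta}\prod_j\|f_j\|_\infty.
\]
\end{proposition}

Balanced words are the analogues of the refutations of XOR games in
\cite{whkn,wh}. A closely related passage from refutations to a finite sequence
of gluing steps appears, for finite games, in \cite{xor}. The device of removing
one function by restricting the others to a complement of its nullspace is used
in \cite{reduction}.

We may assume $N>0$. Let $\cM$ be the set of partitions of $\{1,\dots,N\}$ into
pairs such that paired indices have opposite signs and no two pairs cross. Here
$\{a,b\}$ and $\{a',b'\}$ cross if $a<a'<b<b'$. A trivial word can be erased by
repeatedly deleting adjacent inverse letters. Recording the deleted pairs gives,
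for each $j$, an element $\sigma_j\in\cM$ such that
\begin{equation}\label{match}
\pi_jy_a=\pi_jy_b\quad\text{whenever }\{a,b\}\in\sigma_j.
\end{equation}
For $\sigma\in\cM$, $s\in\R^N$, and a function $Q$ on $\R^N$, define
\[
\Pi_\sigma s=(s_a+s_b)_{\{a,b\}\in\sigma},\qquad\cE(Q)=\sum_a\nu_aQ(e_a),
\]
where $e_a$ are the coordinate vectors. Since $\Pi_\sigma e_a=\Pi_\sigma e_b$
for $\{a,b\}\in\sigma$, the functional $\cE$ annihilates every function of
$\Pi_\sigma s$.

In a pair $a<b$, call $a$ the opener and $b$ the closer. In an element of $\cM$,
each closer is paired with the nearest opener to its left that is not yet
paired. So $\sigma$ is determined by the string with $1$ at its openers and $0$
at its closers. Order $\cM$ lexicographically by these strings. Given $\sigma$
and a vector $c=(c_b)$ indexed by its closers, define $T_c:\R^N\to\R^N$ by
\[
(T_cs)_a=s_a+s_b-c_b,\qquad(T_cs)_b=c_b\qquad(\{a,b\}\in\sigma,\ a<b).
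\]

\begin{lemma}\label{lem:lower}
If $\tau<\sigma$, there is $\sigma'<\sigma$ in $\cM$ such that, for each $c$,
$\Pi_\tau T_cs$ is a function of $\Pi_{\sigma'}s$.
\end{lemma}

\begin{proof}
Let $p$ be the first place where the strings differ. Then $p$ is an opener of
$\sigma$, and it closes a pair $\{q,p\}$ of $\tau$. The pairs that close before
$p$ are the same in $\sigma$ and $\tau$. So $\sigma$ pairs the indices strictly
between $q$ and $p$ among themselves, and it contains pairs $\{q,q'\}$ and
$\{p,p'\}$ with $q<p<p'<q'$.

Form $\sigma'$ by replacing these two pairs with $\{q,p\}$ and $\{p',q'\}$. Each
of the open intervals $(q,p)$, $(p,p')$, $(p',q')$ is a union of pairs of
$\sigma$, so $\sigma'$ has no crossing. From $\nu_q=-\nu_p$ we get
$\nu_{q'}=-\nu_{p'}$. Thus $\sigma'\in\cM$. Its string first differs from that
of $\sigma$ at $p$, so $\sigma'<\sigma$.

The variables $s_q,s_{q'},s_p,s_{p'}$ occur only in coordinates $q$ and $p$ of
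$T_cs$, and $\Pi_\tau$ depends on those coordinates only through their sum.
Hence $\Pi_\tau T_cs$ is a function of $s_q+s_p+s_{p'}+s_{q'}$ and of the sums
over the other pairs of $\sigma$. All of these are determined by
$\Pi_{\sigma'}s$.
\end{proof}

\begin{lemma}\label{lem:eliminate}
Let $\cM_k$ consist of the $k$ smallest elements of $\cM$, and let
$B\subset\R^N$ be a ball. For real polynomials $Q$ of degree $\le d$, cutoffs
$\zeta\in C^1_0(B)$, and Borel functions $h_\tau$ with $|h_\tau|\le1$,
\[
\Big|\int e^{iQ(s)}\prod_{\tau\in\cM_k}h_\tau(\Pi_\tau s)\,\zeta(s)\,ds\Big|
\le C\|\zeta\|_{C^1}\big(1+|\cE(Q)|\big)^{-2^{-k}/d},
\]
where $C$ depends only on $N,d,B$.
\end{lemma}

\begin{proof}
For $k=0$ this follows from \eqref{vdc}, since $\cE$ annihilates constants. Let
$k\ge1$ and let $\sigma$ be the largest element of $\cM_k$. Write the integral
as $I=\int h_\sigma(\Pi_\sigma s)G(s)\,ds$. Use as coordinates $u=\Pi_\sigma s$
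together with the $s_b$ for closers $b$. The Cauchy--Schwarz inequality in $u$
gives
\[
|I|^2\le C\int\Big|\int G(s)\,\overline{G(T_cs)}\,ds\Big|\,dc,
\]
and only $c$ in a fixed bounded set contribute.

Fix $c$. By Lemma \ref{lem:lower}, the inner integral has the form in the
statement with $k-1$ in place of $k$. Its cutoff
$\zeta\cdot\overline{\zeta\circ T_c}$ lies in $C^1_0(B)$ and has norm
$O(\|\zeta\|_{C^1}^2)$. Its phase is $Q-Q\circ T_c$. Since $Q\circ T_c$ is a
function of $\Pi_\sigma s$, we have $\cE(Q-Q\circ T_c)=\cE(Q)$. The induction
hypothesis now gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:word}]
Absorb $\lambda$ into $P$ and assume $|f_j|\le1$. Put $\Phi s=\sum_as_ay_a$, and
fix $\chi\in C^\infty_0(\R^N)$ with integral $1$. By translation invariance,
\[
\Lambda_1=\int_{\R^m}\int_{\R^N}e^{iP(x+\Phi s)}\prod_jf_j(\pi_j(x+\Phi s))\,
\eta(x+\Phi s)\chi(s)\,ds\,dx,
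\]
and only $x$ in a fixed ball $B'$ contribute. By \eqref{match}, $\pi_j\Phi s$ is
a function of $\Pi_{\sigma_j}s$. Lemma \ref{lem:eliminate} with $k=|\cM|$
therefore bounds the inner integral by
\[
C\|\eta\|_{C^1}(1+|P_w(x)|)^{-\delta_0},\qquad P_w(x)=\sum_a\nu_aP(x+y_a),
\]
where $\delta_0=2^{-|\cM|}/d$. Now $P_w$ is a polynomial with $P_w(0)=w(P)$. If
$A=|w(P)|\ge1$, then by \eqref{remez} we have $|P_w|>A^{1/2}$ on $B'$ outside a
set of measure $O(A^{-1/(2d)})$. Integrating in $x$ gives the claim. The case
$A<1$ is trivial.
\end{proof}

\section{The power decay property for transverse subspaces}\label{sec:transverse}

\begin{lemma}\label{lem:lift}
Let $\{V_j\}$ be transverse and let $\mu$ be balanced. There are a balanced word
$w$ and an integer $M\ne0$ such that $w(P)=M\mu(P)$ for all $P$.
\end{lemma}

The second step of the proof is a familiar observation about subdirect products
of groups; see \cite{bm}. For a related lifting theorem for three-player games
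see \cite{wh}.

\begin{proof}
Let $F$ be the group with generators $[y]$, $y\in\R^m$, and the single relation
$[0]=1$. Define $F_j$ in the same way from $V_j$. Let $\rho_j:F\to F_j$ be the
surjective homomorphism $[y]\mapsto[\pi_jy]$, and let $R_j$ be its kernel. Write
$\gamma_s$ for the $s$th term of the lower central series, so that $\gamma_2$ is
the commutator subgroup. Let $\mathrm{ab}:F\to F/\gamma_2F$ be the quotient map.

\emph{Step 1.} Put $w_2=\prod_y[y]^{\mu(y)}$, in any order. Since $\mu$ is
balanced, $\rho_jw_2\in\gamma_2F_j$ for all $j$. Let $\psi$ be the endomorphism
of $F$, or of $F_j$, that squares each generator. It commutes with $\rho_j$. The
quotient $\gamma_s/\gamma_{s+1}$ is generated by $s$-fold commutators, whose
classes are additive in each entry. So $\psi$ acts on this quotient as
multiplication by $2^s$. Define
\[
w_{s+1}=\psi(w_s)\,w_s^{-2^s}\qquad(s\ge2).
\]
By induction $\rho_jw_s\in\gamma_sF_j$ for all $j$. Also
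$\mathrm{ab}(w_{s+1})=(2-2^s)\,\mathrm{ab}(w_s)$. With $r=\max(n,2)$ we obtain
$\mathrm{ab}(w_r)=M\,\mathrm{ab}(w_2)$ for an integer $M\ne0$.

\emph{Step 2.} If $i\ne j$, transversality says that $\pi_j(K_i)=V_j$. Since
$[y]\in R_i$ for $y\in K_i$, it follows that $\rho_j(R_i)=F_j$. The group
$\gamma_rF_j$ is generated by iterated commutators $[u_1,\dots,u_r]$ with
$u_i\in F_j$. Lift each $u_i$ to $F$, choosing the lift in $R_i$ whenever
$i\le n$ and $i\ne j$. As the $R_i$ are normal, the commutator of the lifts lies
in $\gamma_2F\cap\bigcap_{i\ne j}R_i$. Hence this subgroup contains an element
$z_j$ with $\rho_jz_j=\rho_jw_r$. Then
\[
w'=w_r\,z_1^{-1}\cdots z_n^{-1}
\]
lies in every $R_j$, and $\mathrm{ab}(w')=M\,\mathrm{ab}(w_2)$.

\emph{Step 3.} Substituting $y\,0^{-1}$ for $[y]$ maps $F$ into the free group
on the set $\R^m$, and likewise for $F_j$. These substitutions commute with the
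projections. So the image $w$ of $w'$ is a balanced word. Finally
$w(P)=M\sum_y\mu(y)(P(y)-P(0))=M\mu(P)$, because $\sum_y\mu(y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Apply Lemma \ref{lem:lift} and Proposition \ref{prop:word} to each $\mu_i$ in
\eqref{norm}, and take the smallest of the resulting exponents.
\end{proof}

\section{Sublevel sets}\label{sec:sublevel}

We prove Theorem \ref{thm:sublevel}(a). As in \cite{sublevel}, the problem is
lifted to a space with one coordinate for each point of the witness. There we
eliminate the points one at a time. Each step needs only the existence of many
boxes in a set of positive measure, as in \cite{ccw}, and so loses only a power.

\begin{lemma}\label{lem:flow}
Let $1\le k\le N$ and let $B\subset\R^N$ be a ball. Let $Q_1,\dots,Q_k$ be real
polynomials of degree $\le d$ on $\R^N$. For $1\le a,b\le k$ let
$\phi_{ab}=-\phi_{ba}$ be real functions on $\R^N$, with $\phi_{ab}$ invariant
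under translations in the direction $e_a-e_b$. Suppose that
\[
\Big|Q_a-\sum_{b=1}^k\phi_{ab}\Big|\le\eps\qquad(1\le a\le k)
\]
on a Borel set $E\subset B$ of positive measure. Then
\[
\Big|\sum_{a=1}^kQ_a(e_a)\Big|\le C\eps|E|^{-M},
\]
where $M$ depends only on $k,d$, and $C$ only on $N,d,B$.
\end{lemma}

\begin{proof}
If $k=1$ then $\phi_{11}=0$, and the claim follows from \eqref{remez}. Let
$k\ge2$. Use the coordinates
\[
u=(s_1,\dots,s_{k-1}),\qquad v=(s_1+\dots+s_k,\,s_{k+1},\dots,s_N).
\]
For $b<k$, translation in the direction $e_b-e_k$ changes $u_b$ alone. Given
$c\in\R^{k-1}$, let $T_b$ be the map that replaces $u_b$ by $c_b$. These maps
commute. For $S\subset\{1,\dots,k-1\}$ put $T_S=\prod_{b\in S}T_b$.

Applying the Cauchy--Schwarz inequality $k-1$ times, and then H\"older's
inequality in $v$, gives
\[
\iiint\prod_S1_E(T_S(u,v))\,du\,dc\,dv\ge C^{-1}|E|^{2^{k-1}}.
\]
Only $c$ in a fixed bounded set contribute. We can therefore fix $c$ so that
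$E'=\bigcap_ST_S^{-1}E\subset E$ has measure at least $C^{-1}|E|^{2^{k-1}}$.

Let $T_b$ act on functions by composition, and set
\[
A_b=T_b\prod_{a<b}(1-T_a),\qquad\Omega=\prod_{a<k}(1-T_a),
\qquad\text{so that}\quad\sum_{b<k}A_b=1-\Omega.
\]
For any $\phi$, the function $A_b\phi$ is independent of $u_b$. If $\phi$ is
independent of $u_a$, then so is $A_b\phi$, and $\Omega\phi=0$. This applies to
$\phi=\phi_{ak}$. For $a,b<k$ define
\[
\phi'_{ab}=\phi_{ab}+A_b\phi_{ak}-A_a\phi_{bk},\qquad Q'_a=Q_a+A_aQ_k.
\]
Then $\phi'_{ab}=-\phi'_{ba}$. The two added terms are independent of $u_a$ and
$u_b$, so $\phi'_{ab}$ is invariant in the direction $e_a-e_b$.

Write $r_a=Q_a-\sum_{b\le k}\phi_{ab}$. Since $\sum_{b<k}A_b\phi_{ak}=\phi_{ak}$,
\[
Q'_a-\sum_{b<k}\phi'_{ab}=r_a+A_ar_k,\qquad\Omega Q_k=\Omega r_k.
\]
Both right-hand sides are at most $2^k\eps$ in absolute value on $E'$. So the
induction hypothesis bounds $\sum_{a<k}Q'_a(e_a)$, and \eqref{remez} bounds
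$(\Omega Q_k)(e_k)$. In each case the bound is $C\eps$ times a negative power of
$|E'|$.

Finally $(A_aQ_k)(e_a)=(A_aQ_k)(e_k)$, because $A_aQ_k$ is independent of $u_a$.
Summing over $a<k$ gives
\[
\sum_{a\le k}Q_a(e_a)=\sum_{a<k}Q'_a(e_a)+(\Omega Q_k)(e_k),
\]
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sublevel}(a)]
Let $\mu\ne0$ be balanced. Write it as a sum of unit masses with signs $\nu_a$
at points $y_1,\dots,y_N$, with repetitions allowed. For each $j$ there is a
partition $\sigma_j$ of $\{1,\dots,N\}$ into pairs of opposite signs satisfying
\eqref{match}; crossings are now permitted. Put $\Phi s=\sum_as_ay_a$. For fixed
$x\in\R^m$ define
\[
Q_a(s)=\nu_aP(x+\Phi s),\qquad
\phi_{ab}(s)=\nu_a\sum_{j:\,\{a,b\}\in\sigma_j}g_j(\pi_j(x+\Phi s)).
\]
These satisfy the hypotheses of Lemma \ref{lem:flow}, with $k=N$, on the set
$E^x=\{s\in[0,1]^N:x+\Phi s\in E_\eps\}$. Hence
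$P_\mu(x)=\sum_a\nu_aP(x+y_a)$ satisfies $|P_\mu(x)|\le C\eps|E^x|^{-M}$.

Let $\alpha=|E_\eps|>0$. We have $\int|E^x|\,dx=\alpha$ and $|E^x|\le1$, and
$E^x$ is empty for $x$ outside a fixed ball $B'$. So $|E^x|\ge\alpha/(2|B'|)$
for all $x$ in a set of measure at least $\alpha/2$. On that set
$|P_\mu|\le C\eps\alpha^{-M}$. By \eqref{remez},
\[
|\mu(P)|=|P_\mu(0)|\le C\eps\alpha^{-M-d}.
\]
Applying this to the $\mu_i$ in \eqref{norm} gives the result.
\end{proof}

\section{Failure of decay}\label{sec:lower}

For rational subspaces, Christ \cite{sublevel} turns a nonmeasurable
decomposition into a measurable approximate one by thickening a lattice. In
general no lattice is available. We use instead progressions of high rank that
are nearly invariant under the entries of the $\pi_j$. Sets of this kind were
used by Konyagin and {\L}aba \cite{kl} for sums of transcendental dilates.

\begin{lemma}\label{lem:folner}
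For every $\gamma>0$ there are finite sets $A\subset A'\subset\R$ with
$|A|\ge2$, $|A'-A'|\le|A|^{1+\gamma}$, and $\pi_j(A^m)\subset(A')^m$ for all $j$.
\end{lemma}

\begin{proof}
Regard each $\pi_j$ as an $m\times m$ matrix. Let $G_r\subset\R$ be the additive
group generated by $1$ and all products of at most $r$ entries of these
matrices. It is free abelian, and its rank $h(r)\ge1$ grows at most
polynomially. So $h(r+1)<(1+\gamma)h(r)$ for some $r$.

Let $A$ consist of the elements of $G_r$ whose coordinates in a fixed basis lie
in $\{0,\dots,L-1\}$. Let $A'$ consist of $A$ and all coordinates of points of
the sets $\pi_j(A^m)$. Elements of $A'$ have coordinates $O(L)$ in a fixed basis
of $G_{r+1}$. Thus $|A|=L^{h(r)}$ and $|A'-A'|=O(L^{h(r+1)})$. Take $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sublevel}(b)]
By Lemma \ref{lem:abstract}, $P=\sum_jg_j\circ\pi_j$ for some functions $g_j$.
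Fix $\gamma>0$, and take $A,A'$ from Lemma \ref{lem:folner}. For small $\eps$,
let $s$ be the largest integer with $|A|^{(1+2\gamma)s}\le1/\eps$. For
$\alpha\in[0,\rho/s]^s$ put
\[
X=\{\alpha\cdot a:a\in A^s\},\qquad X'=\{\alpha\cdot a:a\in(A')^s\}.
\]
Then $\pi_j(X^m)\subset(X')^m$. Let $x_0$ be the center of $B$. Fix $\rho>0$,
independent of $\eps$, so small that $x_0+X^m$ lies in the concentric half of
$B$.

Choose $\alpha$ uniformly at random. For each nonzero $a\in(A'-A')^s$, the
probability that $|\alpha\cdot a|<\eps$ is at most $Cs\eps$, where $C$ depends
only on $A'$ and $\rho$. The sum of these probabilities is at most
\[
Cs\eps|A|^{(1+\gamma)s}\le Cs|A|^{-\gamma s},
\]
which is less than $1$ for small $\eps$. So we may fix $\alpha$ such that $X'$
is $\eps$-separated and
\[
|X|=|A|^s\ge|A|^{-1}\eps^{-1/(1+2\gamma)}\ge|A|^{-1}\eps^{2\gamma-1}.
\]

The points of $\pi_j(x_0+X^m)$ are $\eps$-separated. Define $\tilde g_j$ to
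equal $g_j(u)$ on the open ball of radius $\eps/2$ about each such point $u$,
and to vanish elsewhere. This is a Borel function. Suppose that $x'\in x_0+X^m$
and $|x-x'|<c\eps$, where $c$ is a small constant depending on $P$ and $B$. Then
$\sum_j\tilde g_j(\pi_jx)=P(x')$ and $|P(x)-P(x')|<\eps$. These balls are
disjoint, so
\[
S_B(\eps)\ge c'(|X|\eps)^m\ge c''\eps^{2m\gamma}.
\]
Since $\gamma$ is arbitrary, (b) follows.
\end{proof}

To pass to oscillatory integrals we use the argument of \cite[\S2.4]{cltt}. Let
$\eta\ge0$ equal $1$ on $B$, and suppose that
$|\Lambda_\lambda|\le C\Theta(|\lambda|)\prod_j\|f_j\|_\infty$ with $\Theta$
bounded and decreasing. The function $\int_{-1}^1(1-|\xi|)e^{it\xi}\,d\xi$ is
nonnegative, and is at least $1/2$ for $|t|\le1$. Substitute
$t=\eps^{-1}(P-\sum_jg_j\circ\pi_j)$ and integrate against $\eta$. This gives
\begin{equation}\label{fejer}
S_B(\eps)\le4C\,\omega(\eps),\qquad\text{where }
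\omega(\eps)=\int_0^1\Theta(\xi/\eps)\,d\xi.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Suppose \eqref{decay} held for such an $\eta$, where we may take $\delta<1$.
Then \eqref{fejer} would give $S_B(\eps)=O(\eps^\delta)$, contrary to Theorem
\ref{thm:sublevel}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
The four planes are transverse. For algebraic $\theta$, apply Corollary
\ref{cor:algebraic}. For transcendental $\theta$, apply \S\ref{sub:examples} and
Theorem \ref{thm:necessary}.

For the last assertion let $B=[0,1]^4$ and $\theta=p/q+\beta\in(2,3)$, with
$p,q$ positive integers and $0<|\beta|<1/20$. Put $L=1/(20|\beta|)$. In the
construction of \S\ref{sub:examples} take
\[
\phi(u)=\langle Lu\rangle/(L\beta),
\]
where $\langle t\rangle\in[-\frac12,\frac12)$ is congruent to $t$ modulo $1$.
Consider the points of $B$ at which $Lx_i=n_i+r_i$ for $i=1,2$, with
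$n_i\in\Z$, $|r_i|\le1/20$, and $q\mid n_2$. They form a set of measure at least
$1/(400q)$. On it $|\beta n_2|\le1/10$, so
\[
\langle Lu_j\rangle=r_1+t_jr_2\quad(j\le3),\qquad
\langle Lu_4\rangle=r_1+\theta r_2+\beta n_2.
\]
Thus \eqref{phi} holds with $z=n_2/L$, and $|x_2-z|\le|\beta|$. By
\eqref{error},
\begin{equation}\label{slow}
S_B(5|\beta|)\ge1/(400q).
\end{equation}

Given $\Theta$, we have $\omega(\eps)\to0$ as $\eps\to0$. Choose
$\beta_q\in(0,1/20)$ with $\omega(5\beta_q)<q^{-2}$. By Baire's theorem there is
a $\theta\in(2,3)$ such that $0<|\theta-p/q|<\beta_q$ for pairs $(p,q)$ with $q$
arbitrarily large. For this $\theta$, \eqref{slow} contradicts \eqref{fejer}
whatever the value of $C$.
\end{proof}

\section{Further remarks}\label{sec:further}

By \cite[Theorem 8.1]{cltt}, the uniform power decay property is preserved when
finitely many hyperplanes are adjoined to a collection. With Corollary
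\ref{cor:algebraic}, this gives that property for every algebraic collection of
lines and planes in $\R^3$.

We have not proved that a finite witness implies power decay when the subspaces
are not transverse. Transversality was used only in Step 2 of Lemma
\ref{lem:lift}. By Proposition \ref{prop:word}, the characterization would hold
for all subspaces if the following algebraic question had an affirmative answer.

\begin{question}
If $P$ has a finite witness, is there a balanced word $w$ with $w(P)\ne0$?
\end{question}

We also do not know whether nondegeneracy alone forces the norm of
$\Lambda_\lambda$ to tend to zero. Theorem \ref{thm:four} shows that any such
rate must depend on the subspaces. The exponents $\delta$ produced by our proofs
are very small, and we have made no attempt to optimize them.

\end{document}
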